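# Higher-rank graph models and Cantor diagonals for all UCT Kirchberg algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spielberg realised every stable UCT Kirchberg algebra by a hybrid of 1-graphs and 2-graphs. We show that a single row-finite 2-graph suffices. We also construct 3-graph models whose path groupoids are principal. It follows that every unital UCT Kirchberg algebra has a C\*-diagonal with Cantor spectrum. For each algebra we determine the least rank of a principal graph model and the least dynamic asymptotic dimension of a principal ample groupoid model.

## 1. Introduction

A *Kirchberg algebra* is a separable, nuclear, simple, purely infinite C\*-algebra. It is either unital or stable.

### Previous results

**Graph models.** Szymański [Sz] realised the stable UCT Kirchberg algebras with free $K_1$ as graph algebras. Spielberg [Sp] realised all stable UCT Kirchberg algebras by gluing product 2-graphs together along 1-graphs. The resulting objects are neither higher-rank graphs nor row-finite. Katsura [Ka] gave models by topological graphs. Ruiz, Sims and Sørensen [RSS] showed that, up to stable isomorphism, every UCT Kirchberg algebra is a *direct limit* of 2-graph algebras.

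**Groupoid models.** Clark, Fletcher and an Huef [CFH] extended Spielberg's construction to give ample groupoid models in the unital case. These groupoids are not principal.

Principal ample models were known in special cases. These include Kirchberg algebras with the K-theory of a simple AF algebra or of certain A$\mathbb T$ algebras [BCSS], and the Cuntz algebras $\mathcal O_n$ with $n<\infty$ [SW, ES1].

In 2026, Evington and Sibbel [ES2, ES3] proved that every UCT Kirchberg algebra has a principal étale model with finite-dimensional unit space. Oyetunbi and Yang [OY] obtained this independently of [ES3]. These constructions use a minimal homeomorphism of an infinite compact space with the K-theory of a point. Such a space is connected, so they do not give ample groupoids.

### New results

All $k$-graphs below are countable, row-finite and without sources. We say that $\Lambda$ *models* a Kirchberg algebra $A$ if either

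- $A$ is stable and $A\cong C^*(\Lambda)$, or
- $A$ is unital and $A\cong p_vC^*(\Lambda)p_v$ for a vertex $v$.

Corners cannot be avoided in the unital case, because a unital $C^*(\Lambda)$ has finitely many vertices and hence finitely generated K-theory [Ev].

**Theorem A.** *Every UCT Kirchberg algebra is modelled by a strongly connected aperiodic 2-graph. In particular, every pair of countable abelian groups is the K-theory of a row-finite 2-graph algebra.*

Rank two is necessary whenever $K_1$ is not free, since 1-graph algebras have free $K_1$.

Call a $k$-graph *principal* if its path groupoid is principal. Write $\operatorname{dad}$ for dynamic asymptotic dimension, and put
$$\kappa(A)=\begin{cases}1&\text{if $K_1(A)$ is torsion-free,}\\ 2&\text{otherwise.}\end{cases}$$

**Theorem B.** *Let $A$ be a UCT Kirchberg algebra and let $\kappa=\kappa(A)$.*

1. *$A$ is modelled by a cofinal principal $(\kappa+1)$-graph whose path groupoid has dynamic asymptotic dimension $\kappa$.*
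2. *If $\Lambda$ is a principal $k$-graph and $C^*(\Lambda)$ is Morita equivalent to $A$, then $k\ge\kappa+1$.*
3. *If $\mathcal G$ is a second countable, Hausdorff, principal, ample groupoid and $C_r^*(\mathcal G)$ is Morita equivalent to $A$, then $\operatorname{dad}\mathcal G\ge\kappa$.*

**Corollary C.** *Every UCT Kirchberg algebra $A$ is isomorphic to $C_r^*(\mathcal G)$ for a second countable, Hausdorff, amenable, minimal, principal, ample groupoid with $\operatorname{dad}\mathcal G=\kappa(A)$. If $A$ is unital, it has a C\*-diagonal with Cantor spectrum and diagonal dimension at most $\kappa(A)$.*

To my knowledge, it was not previously known that every stable UCT Kirchberg algebra is a $k$-graph algebra for any $k$. Corollary C gives the ampleness of [Sp, CFH] and the principality of [ES3, OY] in one model, and lowers the dimension of the unit space in [ES3, OY] to zero.

### Method and sources of ideas

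Spielberg uses hybrids to form a direct sum of the K-theories of product graphs. We instead form a single tensor product over a ring $R\cong\mathbb Z\times\mathbb Z\times R'$ generated by a nonnegative irreducible matrix. One factor of $R$ carries $K_0$, another carries $K_1$, and the third contributes nothing. Polynomials with nonnegative coefficients take arbitrary values in the first two factors. This also lets us remove isotropy without changing K-theory.

Several ingredients are adapted from earlier work.

- The use of product graphs to shift degree comes from [Sp].
- The block matrix in Lemma 3.3 is a polynomial version of one used by Katsura [Ka]; compare [Sz].
- Encoding graphs by matrices over $\mathbb N[t]$ is standard in symbolic dynamics.
- Section 5 draws on rank-two Bratteli diagrams [PRRS], crossed-product graphs [FPS] and the twisted products of [BCSS]. Its orbits of periods $n$ and $n+1$ are modelled on Rokhlin towers.

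## 2. Conventions and quoted results

We write $\mathbb N=\{0,1,2,\dots\}$ and follow [KP]. A $k$-graph is a category $\Lambda$ with a functor $d:\Lambda\to\mathbb N^k$ such that each path of degree $m+n$ factors uniquely as a path of degree $m$ followed by one of degree $n$. The product $\lambda\mu$ is defined when $s(\lambda)=r(\mu)$. Our standing assumption is that each $v\Lambda^n=r^{-1}(v)\cap d^{-1}(n)$ is finite and nonempty. We identify a directed graph with its path category.

Let $\Lambda^\infty$ be the infinite path space, with shifts $\sigma^m$ and compact open cylinders $Z(\lambda)$. The path groupoid is
$$\mathcal G_\Lambda=\{(x,m-m',y):\sigma^mx=\sigma^{m'}y\}.$$
A path $x\in\Lambda^\infty$ is *aperiodic* if $\sigma^mx=\sigma^{m'}x$ implies $m=m'$. Thus $\Lambda$ is principal exactly when all its infinite paths are aperiodic. The $k$-graph $\Lambda$ is

- *aperiodic* if every vertex is the range of an aperiodic infinite path;
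- *cofinal* if for each vertex $v$ and each $x\in\Lambda^\infty$ there is a vertex $u$ on $x$ with $v\Lambda u\ne\emptyset$;
- *strongly connected* if $v\Lambda u\neq\emptyset$ for all vertices $u,v$.

On the free abelian group $\mathbb Z\Lambda^0$ define commuting endomorphisms
$$M_i\delta_v=\sum_{\lambda\in v\Lambda^{e_i}}\delta_{s(\lambda)}\qquad(1\le i\le k).$$
We write $H_*(\Lambda)$ for the homology of the Koszul complex of $1-M_1,\dots,1-M_k$.

An étale groupoid $\mathcal G$ has $\operatorname{dad}\mathcal G\le k$ if the following holds [GWY]. For every open relatively compact $K\subseteq\mathcal G$, there are open sets $U_0,\dots,U_k$ covering $r(K)\cup s(K)$ such that each set
$$K|_{U_j}=\{g\in K:r(g),s(g)\in U_j\}$$
generates a relatively compact subgroupoid.

We use the following results.

**(F1)** The groupoid $\mathcal G_\Lambda$ is second countable, Hausdorff, ample and amenable. The algebra $C^*(\Lambda)\cong C_r^*(\mathcal G_\Lambda)$ is separable, nuclear and satisfies the UCT. If $\Lambda$ is aperiodic and cofinal, then $\mathcal G_\Lambda$ is minimal and $C^*(\Lambda)$ is simple [KP]. If in addition every vertex projection is infinite, then $C^*(\Lambda)$ is purely infinite [BCS, Corollary 5.1].

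**(F2)** There is a spectral sequence converging to $K_*(C^*(\Lambda))$, with $E^2_{ij}=H_i(\Lambda)$ for even $j$ and $E^2_{ij}=0$ for odd $j$ [Ev]. In particular, $K_1(C^*(\Lambda))\cong H_1(\Lambda)$ for every 2-graph. For any $k$, if $H_i(\Lambda)=0$ for all $i\ge2$, then
$$K_0(C^*(\Lambda))\cong H_0(\Lambda),\qquad K_1(C^*(\Lambda))\cong H_1(\Lambda).$$
Here $[\delta_v]$ corresponds to $[p_v]$. Indeed, the edge map is induced by the inclusion of the AF algebra $C^*(\Lambda\times_d\mathbb Z^k)$ in its crossed product by $\mathbb Z^k$. This crossed product is $C^*(\Lambda)\otimes\mathcal K$, and $p_{(v,0)}$ becomes $p_v\otimes e_{00}$.

**(F3)** A nonunital Kirchberg algebra is stable (Zhang). Stable UCT Kirchberg algebras are classified by $(K_0,K_1)$, and unital ones by $(K_0,[1],K_1)$ (Kirchberg–Phillips). See [Rø, Proposition 4.1.3 and Theorem 8.4.1].

**(F4)** Let $\mathcal G$ be second countable, Hausdorff, principal and ample. If $\operatorname{dad}\mathcal G=0$, then $C_r^*(\mathcal G)$ has nuclear dimension zero, and so is AF [GWY, Theorem 8.6]. If $\operatorname{dad}\mathcal G\le1$, then the groupoid homology $H_1(\mathcal G)$ is torsion-free and is isomorphic to $K_1(C_r^*(\mathcal G))$ [BDGW, Theorem A and Corollary C].

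**Lemma 2.1.** *Let $A$ be a UCT Kirchberg algebra. Let $\Lambda$ be an aperiodic cofinal $k$-graph with infinitely many vertices and at least two loops of degree $e_1$ at each vertex. Suppose that $H_i(\Lambda)\cong K_i(A)$ for $i=0,1$, that $H_i(\Lambda)=0$ for $i\geq2$, and that every element of $H_0(\Lambda)$ is the class of a vertex. Then $\Lambda$ models $A$.*

*Proof.* If $\lambda\ne\mu$ are loops of degree $e_1$ at $v$, then
$$p_v\sim s_\lambda s_\lambda^*\le p_v-s_\mu s_\mu^*<p_v.$$
By (F1), $C^*(\Lambda)$ is a UCT Kirchberg algebra. It is nonunital because $\Lambda^0$ is infinite. By (F2), it has the K-groups of $A$, and every element of its $K_0$-group is $[p_v]$ for some $v$. Apply (F3) to $C^*(\Lambda)$ if $A$ is stable. If $A$ is unital, apply it to the full corner at a vertex representing $[1_A]$. ∎

## 3. Weighted graphs

### The coefficient ring

Put
$$q=(t+1)(t+2)=t^2+3t+2,\qquad h=(t-6)q-1.$$
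Then
$$qh=t^5-23t^3-67t^2-71t-26.$$
The polynomials $t+1$, $t+2$ and $h$ are pairwise comaximal in $\mathbb Z[t]$. The Chinese remainder theorem gives
$$R:=\mathbb Z[t]/(qh)\cong\mathbb Z\times\mathbb Z\times R',\qquad R'=\mathbb Z[t]/(h).$$
The first two coordinates are evaluation at $-1$ and at $-2$. We write $R$-modules and complexes of $R$-modules as triples. Homology and tensor products over $R$ are computed coordinatewise.

Let $T$ be the directed graph with vertices $0,\dots,4$ and the following edges:

- one edge with range $j$ and source $j+1$, for $0\le j\le3$;
- $26$, $71$, $67$ and $23$ edges with range $4$ and source $0$, $1$, $2$ and $3$, respectively.

This graph is strongly connected. Under the group isomorphism $\mathbb ZT^0\to R$ given by $\delta_j\mapsto t^j$, its vertex matrix becomes multiplication by $t$.

### From weighted graphs to ordinary graphs

A *weighted $k$-graph* is a $k$-graph $\Gamma$ with a functor $w:\Gamma\to\mathbb N$. On the free $R$-module $R\Gamma^0$ define the *weighted vertex matrices*
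$$B_i\delta_v=\sum_{\gamma\in v\Gamma^{e_i}}t^{w(\gamma)}\delta_{s(\gamma)}.$$
They commute by unique factorisation. Let $C_\bullet(\Gamma)$ be the Koszul complex of $1-B_1,\dots,1-B_k$.

Give a product $\Gamma\times\Gamma'$ the sum of the two weights. Its weighted vertex matrices are $B_i\otimes1$ and $1\otimes B'_j$, so
$$C_\bullet(\Gamma\times\Gamma')\cong C_\bullet(\Gamma)\otimes_RC_\bullet(\Gamma').\tag{1}$$

Define
$$\widehat\Gamma=\{(\gamma,\tau)\in\Gamma\times T:\ |\tau|=w(\gamma)\},\qquad d(\gamma,\tau)=d(\gamma).$$
This is a subcategory of $\Gamma\times T$ with vertex set $\Gamma^0\times T^0$.

**Lemma 3.1.** *$\widehat\Gamma$ is a row-finite $k$-graph without sources. The map $\delta_{(v,j)}\mapsto t^j\delta_v$ induces an isomorphism $H_*(\widehat\Gamma)\cong H_*(C_\bullet(\Gamma))$.*

*Proof.* Suppose $d(\gamma,\tau)=m+n$. There is a unique factorisation $\gamma=\gamma_1\gamma_2$ with degrees $m$ and $n$. There is then a unique factorisation $\tau=\tau_1\tau_2$ with $|\tau_i|=w(\gamma_i)$. This proves the factorisation property. The sets $(v,j)\widehat\Gamma^n$ are finite and nonempty because the corresponding sets in $\Gamma$ and $T$ are.

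The stated map is a group isomorphism $\mathbb Z\widehat\Gamma^0\to R\Gamma^0$. It sends
$$M_i\delta_{(v,j)}=\sum_{\gamma\in v\Gamma^{e_i}}\ \sum_{\tau\in jT^{w(\gamma)}}\delta_{(s(\gamma),s(\tau))}$$
to $\sum_\gamma t^{j+w(\gamma)}\delta_{s(\gamma)}=B_i(t^j\delta_v)$. It therefore identifies the two Koszul complexes. ∎

We use this isomorphism to regard $H_*(\widehat\Gamma)$ as an $R$-module.

Call a weighted $k$-graph *admissible* if:

- (a) it is aperiodic and has infinitely many vertices;
- (b) every ordered pair of vertices is joined by a path of weight $0$;
- (c) each vertex has at least two loops of degree $e_1$ and weight $0$;
- (d) some vertex has a loop of weight $1$.

A product of admissible weighted graphs is admissible. For (a), note that a product of aperiodic infinite paths is aperiodic.

**Lemma 3.2.** *If $\Gamma$ is admissible, then $\widehat\Gamma$ is strongly connected and aperiodic, and has at least two loops of degree $e_1$ at each vertex.*

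*Proof.* By (b), we can change the $\Gamma^0$-coordinate of a vertex arbitrarily while fixing its $T^0$-coordinate. At the vertex in (d), we can change the $T^0$-coordinate arbitrarily, since $T$ is strongly connected. Hence $\widehat\Gamma$ is strongly connected. The loops in (c) lift to loops.

Given a vertex $(v,j)$, choose an aperiodic $x\in\Gamma^\infty$ with range $v$ and any $y\in T^\infty$ with range $j$. The formula
$$\hat x(m,n)=\Big(x(m,n),\ y\big(w(x(0,m)),\,w(x(0,n))\big)\Big)$$
defines an infinite path in $\widehat\Gamma$ with range $(v,j)$. Projection to $\Gamma$ commutes with the shifts, so $\hat x$ is aperiodic. ∎

### Rank-one building blocks

Let $L$ be the free abelian group with basis $\delta_0,\delta_1,\dots$. For $a\in\operatorname{End}(L)$, let $[a]$ be the complex $L\xrightarrow{a}L$ in degrees $1$ and $0$.

**Lemma 3.3.** *For any $a_0,a_1\in\operatorname{End}(L)$ there is an admissible weighted 1-graph $E=E(a_0,a_1)$ with an $R$-linear chain homotopy equivalence*
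$$C_\bullet(E)\longrightarrow([a_0],[a_1],0).$$
*For each $i\in\mathbb N$, the degree-zero part of this map sends some vertex to $(\delta_i,\delta_i,0)$.*

*Proof.* The triple $\varphi=(a_0,a_1,\mathrm{id})$ is an endomorphism of the free module $R^{(\mathbb N)}$, so it is a column-finite matrix over $R$. Lift it to a column-finite matrix $\Phi$ over $\mathbb Z[t]$. Write $\Phi=Y-X$ with $X$ and $Y$ column-finite over $\mathbb N[t]$. Add $1+t$ to the $(i,j)$ entries of both $X$ and $Y$ whenever $|i-j|\le1$. This preserves column-finiteness and the difference $Y-X$.

Put
$$B=\begin{pmatrix}2&X\\1&1+Y\end{pmatrix}.$$
Let $E$ have vertex set $\mathbb N\sqcup\mathbb N$. The number of edges of weight $m$ with range $v$ and source $u$ is defined to be the coefficient of $t^m$ in $B_{uv}$. Then $E$ is row-finite, and its weighted vertex matrix is the image of $B$ over $R$.

Each vertex has at least two loops of weight $0$, so $E$ is aperiodic and has no sources. Edges of weight $0$ join the two copies of each $i$ in both directions. They also join consecutive vertices of the second copy in both directions. Each vertex of the second copy has a loop of weight $1$. Thus $E$ is admissible.

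Over $R$ we have
$$B-1=\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&0\\0&\varphi\end{pmatrix}\begin{pmatrix}1&X\\0&1\end{pmatrix}.$$
The outer factors are invertible. So $C_\bullet(E)$ is isomorphic to the direct sum of a contractible complex and $R^{(\mathbb N)}\xrightarrow{\varphi}R^{(\mathbb N)}$. In degree zero, the projection onto the latter is $(\xi,\eta)\mapsto\eta-\xi$. It sends the $i$th vertex of the second copy to the $i$th basis vector. Finally, the third coordinate of $\varphi$ is the identity, so that coordinate is contractible and can be discarded. ∎

## 4. Proof of Theorem A

Let $G_0,G_1$ be countable abelian groups. For $i=0,1$, choose a surjection $L\to G_i$ under which every element of $G_i$ is the image of infinitely many basis vectors. Its kernel is free of countably infinite rank. We obtain exact sequences
$$0\longrightarrow L\xrightarrow{a_i}L\longrightarrow G_i\longrightarrow0.$$

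Define shifts on $L$ by
$$S\delta_n=\delta_{n+1},\qquad S'\delta_{n+1}=\delta_n,\qquad S'\delta_0=0.$$
The complex $[S]$ is the direct sum of a contractible complex and $\mathbb Z\delta_0$ in degree $0$. The complex $[S']$ is the direct sum of a contractible complex and $\mathbb Z\delta_0$ in degree $1$.

Set
$$\Gamma_2=E(a_0,a_1)\times E(S,S').$$
This is an admissible weighted 2-graph. By (1) and Lemma 3.3,
$$C_\bullet(\Gamma_2)\simeq\big([a_0]\otimes[S],\ [a_1]\otimes[S'],\ 0\big).$$
The first coordinate is homotopy equivalent to $[a_0]$. The second is homotopy equivalent to $[a_1]$ shifted up by one degree. Lemma 3.1 now gives
$$H_0(\widehat\Gamma_2)=(G_0,0,0),\qquad H_1(\widehat\Gamma_2)=(0,G_1,0),\qquad H_2(\widehat\Gamma_2)=0.\tag{2}$$

Given $g\in G_0$, choose a basis vector $\delta_i$ mapping to $g$. Let $v$ be the vertex of $E(a_0,a_1)$ that Lemma 3.3 associates to $\delta_i$. Let $v'$ be the vertex of $E(S,S')$ associated to $\delta_0$. The vertex $((v,v'),0)$ of $\widehat\Gamma_2$ corresponds to $\delta_v\otimes\delta_{v'}$ and so has class $g$.

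By (F2), $C^*(\widehat\Gamma_2)$ has K-groups $(G_0,G_1)$. Taking $G_i=K_i(A)$, Lemmas 3.2 and 2.1 show that $\widehat\Gamma_2$ is a strongly connected aperiodic 2-graph that models $A$. ∎

We will also need the admissible weighted 1-graph $\Gamma_1=E(a_0,S')$. By Lemmas 3.1 and 3.3,
$$H_0(\widehat\Gamma_1)=(G_0,0,0),\qquad H_1(\widehat\Gamma_1)=(0,\mathbb Z,0).\tag{3}$$
Again, every element of $G_0$ is the class of a vertex.

## 5. Removing isotropy

**Proposition 5.1.** *Let $\Gamma$ be an admissible weighted $k$-graph, where $k\geq1$, and let $Q$ be a countable torsion-free abelian group. There are a $(k+1)$-graph $\Sigma$ and an $R$-module $J=(\mathbb Z,Q,J')$ with the following properties.*

1. *$H_i(\Sigma)\cong H_i(\widehat\Gamma)\otimes_RJ$ for all $i$. There is $\omega\in J$ with first coordinate $1$ such that, for every vertex $\xi$ of $\widehat\Gamma$, the element $[\delta_\xi]\otimes\omega$ is the class of a vertex of $\Sigma$.*
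2. *$\Sigma$ is cofinal, has infinitely many vertices, and has at least two loops of degree $e_1$ at each vertex.*
3. *$\Sigma$ is principal.*
4. *$\mathcal G_\Sigma$ and each reduction $\mathcal G_\Sigma|_{Z(v)}$, $v\in\Sigma^0$, have dynamic asymptotic dimension at most $k$.*

### Construction

We begin with a positivity observation:
$$\text{for all }a,b\in\mathbb Z\text{ there is a nonzero }f\in\mathbb N[t]\text{ with }f(-1)=a,\ f(-2)=b.\tag{4}$$
Indeed, take $f=a+(a-b)(t+1)+Nq$ with $N$ large.

Write $Q$ as the direct limit of maps $b_n:\mathbb ZV_{n-1}\to\mathbb ZV_n$, $n\ge1$, where the $V_n$ are disjoint nonempty finite sets. For $Q\neq0$, use an increasing sequence of nonzero finitely generated subgroups. For $Q=0$, use zero maps.

Choose $o_n\in V_n$. Let $c_n:\mathbb ZV_{n-1}\to\mathbb ZV_n$ send $\delta_{o_{n-1}}$ to $\delta_{o_n}$ and all other basis vectors to zero. The direct limit of the maps $c_n$ is $\mathbb Z$, generated by the class of $\delta_{o_0}$.

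We build a weighted 1-graph $D$ with vertex set $\bigsqcup_nV_n$. Vertices in $V_n$ have *level* $n$. Fix $n\geq 1$, $u\in V_{n-1}$ and $u'\in V_n$. Since $n^k$ and $(n+1)^k$ are coprime, (4) gives nonzero $f,g\in\mathbb N[t]$ such that
$$n^kf+(n+1)^kg\quad\text{equals }(c_n)_{u'u}\text{ at }-1\text{ and }(b_n)_{u'u}\text{ at }-2.\tag{5}$$
Write $f=\sum f_jt^j$ and $g=\sum g_jt^j$. The edges of weight $j$ with range $u$ and source $u'$ are the elements of the disjoint union of
$$f_j\text{ copies of }(\mathbb Z/n)^k\quad\text{and}\quad g_j\text{ copies of }(\mathbb Z/(n+1))^k.$$
There are no other edges. Let $W_n$ be the finite set of edges with range in $V_{n-1}$.

Translation on each copy defines an action $\alpha$ of $\mathbb Z^k$ on $D$. It fixes vertices and preserves weights. The stabiliser of an edge in $W_n$ is $n\mathbb Z^k$ or $(n+1)\mathbb Z^k$.

Let $\Delta$ be the set $\Gamma\times D$, with coordinatewise range and source, and with
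$$(\gamma,\mu)(\gamma',\mu')=\big(\gamma\gamma',\ \mu\,\alpha_{d(\gamma)}(\mu')\big),$$
$$d(\gamma,\mu)=(d(\gamma),|\mu|),\qquad w(\gamma,\mu)=w(\gamma)+w(\mu).$$
Composition is associative because $\alpha$ is an action by automorphisms fixing the vertices. A splitting of $d(\gamma,\mu)$ determines factorisations $\gamma=\gamma_1\gamma_2$ and $\mu=\mu_1\mu_2$. The unique corresponding factorisation in $\Delta$ is
$$(\gamma,\mu)=(\gamma_1,\mu_1)\big(\gamma_2,\alpha_{-d(\gamma_1)}(\mu_2)\big).$$
Thus $\Delta$ is a weighted $(k+1)$-graph, row-finite and without sources. Define
$$\Sigma=\widehat\Delta.$$
Its vertices are the triples $(v,u,j)\in\Gamma^0\times D^0\times T^0$. The level of such a vertex is the level of $u$.

### Proof of part 1

Let $B_D$ be the weighted vertex matrix of $D$. It maps $RV_{n-1}$ to $RV_n$, and its entries are the polynomials in (5). Hence
$$J:=\varinjlim(RV_n,B_D)=(\mathbb Z,Q,J')$$
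for some $R'$-module $J'$. The module $J$ is flat, being a direct limit of free modules.

The map $1-B_D$ on $\bigoplus_nRV_n$ is injective, since it preserves the lowest nonzero component of a vector. Its cokernel is $J$. Thus $C_\bullet(D)$ is a free resolution of $J$.

The weighted vertex matrices of $\Delta$ equal those of the product $\Gamma\times D$, since only composition was changed. Therefore $C_\bullet(\Delta)\cong C_\bullet(\Gamma)\otimes_RC_\bullet(D)$. Because $C_\bullet(\Gamma)$ is a bounded complex of free modules and $J$ is flat,
$$H_i(\Sigma)\cong H_i(C_\bullet(\Gamma)\otimes_RJ)\cong H_i(\widehat\Gamma)\otimes_RJ.$$
Let $\omega\in J$ be the class of $\delta_{o_0}$. Its first coordinate is $1$, and the vertex $(v,o_0,j)$ has class $[\delta_{(v,j)}]\otimes\omega$.

### Proof of part 2

For each $u\in D^0$, the paths of $\Sigma$ whose $D$-component is $u$ form a copy of $\widehat\Gamma$. By Lemma 3.2, this copy is strongly connected and supplies the required loops.

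Suppose $u'$ has greater level than $u$. The polynomials $f,g$ were nonzero, so there is a path $\mu\in uDu'$. For any $v$ and $j$, the path $(v,\mu)$ of $\Delta$ lifts to a path of $\Sigma$ with range $(v,u,j)$. Its source lies in the copy of $\widehat\Gamma$ over $u'$.

It follows that $\xi\Sigma\eta\ne\emptyset$ whenever the vertex $\eta$ has greater level than the vertex $\xi$. Every infinite path contains vertices of arbitrarily large level, so $\Sigma$ is cofinal.

### Proof of part 3

Write degrees in $\Sigma$ as $(m,l)\in\mathbb N^k\times\mathbb N$. For $x\in\Sigma^\infty$, the $D$-component of $x(0,(m,l))$ does not depend on $m$. To see this, factor the path at degree $(0,l)$; the second factor has a vertex as its $D$-component.

As $l$ varies, these components are the initial segments of a path $\pi(x)\in D^\infty$. The composition rule in $\Delta$ gives
$$\pi(\sigma^{(m,l)}x)=\alpha_{-m}\big(\sigma^l\pi(x)\big).$$

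Let $\ell(x)$ be the level of $r(x)$. For $n>\ell(x)$, let $z_n(x)$ be the unique edge of $\pi(x)$ in $W_n$. The function $z_n$ is locally constant on its domain. If $\sigma^{(m,l)}x=\sigma^{(m',l')}y$, then
$$\ell(x)+l=\ell(y)+l',\qquad z_n(x)=\alpha_{m-m'}\big(z_n(y)\big)\quad\text{for all }n>\ell(x)+l.\tag{6}$$

Take $x=y$. Then $l=l'$, and $m-m'$ belongs to $n\mathbb Z^k\cup(n+1)\mathbb Z^k$ for all large $n$. This forces $m=m'$. Hence every infinite path is aperiodic.

### Proof of part 4

Write $\mathbf 1=(1,\dots,1)\in\mathbb N^{k+1}$. For a finite set $F\subseteq\Sigma^0$ and an integer $b\ge1$, put
$$K(F,b)=\{(x,p-p',y):\ r(x),r(y)\in F,\ \ 0\le p,p'\le b\mathbf 1,\ \ \sigma^px=\sigma^{p'}y\}.$$
These sets are symmetric, and they are compact and open by row-finiteness. Every compact subset of $\mathcal G_\Sigma$ lies in one of them. For the reduction to $Z(v)$, the same is true with $F=\{v\}$.

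It therefore suffices to treat $K=K(F,b)$. We may assume that all vertices of $F$ have level at most $b$. Fix $n>(k+1)b$. In particular $n>2b$, so (6) applies at this $n$ to every element of $K$.

*A colouring of $W_n$.* For $N\in\{n,n+1\}$, give $m\in\mathbb Z^k$ the least colour $j\in\{0,\dots,k\}$ such that
$$\operatorname{dist}\Big(\frac{m_i}N-\frac j{k+1},\ \mathbb Z\Big)\ge\frac1{2(k+1)}\qquad(1\le i\le k).$$
Each coordinate excludes at most one colour, so such a $j$ exists.

In each coordinate, the points of colour $j$ avoid an $N$-periodic family of open intervals of length $N/(k+1)>b$. Consequently:

$(*)$ A sequence of points of one colour, with consecutive terms at sup-distance at most $b$, has diameter less than $N$.

The colouring descends to $(\mathbb Z/N)^k$, and so colours $W_n$. Put
$$U_j=\{x\in\Sigma^\infty:\ r(x)\in F,\ z_n(x)\text{ has colour }j\}.$$
These $k+1$ open sets cover $r(K)\cup s(K)$.

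*The generated subgroupoids.* Consider a product $g=g_1\cdots g_\nu$, where $g_i=(x_{i-1},\theta_i,x_i)\in K$ and all $x_i$ lie in $U_j$. Write
$$\beta_i=\theta_1+\dots+\theta_i=(\beta_i',\beta_i'')\in\mathbb Z^k\times\mathbb Z,\qquad\beta_0=0.$$
By (6),
$$z_n(x_i)=\alpha_{-\beta_i'}(z_n(x_0)),\qquad\beta_i''=\ell(x_i)-\ell(x_0).$$
Lift $z_n(x_0)$ to a point $m\in\mathbb Z^k$ and apply $(*)$ to the sequence $m-\beta'_i$. This gives $\|\beta_i'\|_\infty\le n$. Also $|\beta_i''|\le b$. Hence $\|\beta_i\|_\infty\le n$ for all $i$.

Let $P=(n+b)\mathbf 1$. For each $i$, choose $p,p'\le b\mathbf 1$ with $p-p'=\theta_i$ and $\sigma^px_{i-1}=\sigma^{p'}x_i$. Since $P-\beta_{i-1}-p\ge0$, we may apply the shift by this vector to obtain
$$\sigma^{P-\beta_{i-1}}x_{i-1}=\sigma^{P-\beta_i}x_i.$$
Therefore $\sigma^Px_0=\sigma^{P-\beta_\nu}x_\nu$, and so $g\in K(F,2n+b)$.

The subgroupoid generated by $K|_{U_j}$ thus lies in a compact set. This completes the proof of Proposition 5.1. ∎

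## 6. Proof of Theorem B

**Part 1.** Let $G_i=K_i(A)$, and let $\Gamma_1,\Gamma_2$ be as in Section 4. Apply Proposition 5.1 to
$$(\Gamma,Q)=\begin{cases}(\Gamma_1,G_1)&\text{if }\kappa=1,\\(\Gamma_2,\mathbb Z)&\text{if }\kappa=2.\end{cases}$$
We obtain a cofinal principal $(\kappa+1)$-graph $\Sigma$ with $\operatorname{dad}\mathcal G_\Sigma\le\kappa$. By (3) or (2), respectively,
$$H_0(\Sigma)\cong G_0,\qquad H_1(\Sigma)\cong G_1,\qquad H_i(\Sigma)=0\quad(i\ge2).$$
Every element of $H_0(\widehat\Gamma)=(G_0,0,0)$ is a vertex class, and $\omega$ has first coordinate $1$. Hence every element of $H_0(\Sigma)$ is a vertex class. Lemma 2.1 shows that $\Sigma$ models $A$. The equality $\operatorname{dad}\mathcal G_\Sigma=\kappa$ follows from part 3.

**Part 2.** A principal 1-graph has no cycles, so its algebra is AF [KPR]. It cannot be Morita equivalent to $A$. It remains to show that the algebra of a principal 2-graph has torsion-free $K_1$.

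Let $\Lambda$ be a 2-graph, and suppose that $K_1(C^*(\Lambda))\cong H_1(\Lambda)$ has an element of prime order $p$. The Koszul complex consists of free abelian groups. By the universal coefficient theorem, its reduction modulo $p$ has nonzero second homology. Thus there is a nonzero, finitely supported $\xi\in\mathbb F_p\Lambda^0$ with
$$M_1\xi=M_2\xi=\xi.$$

In particular, $M_1M_2\xi=\xi$. So each vertex in the support of $\xi$ is the source of a path of degree $(1,1)$ whose range is also in the support. Since the support is finite, there is a path $\lambda$ with $r(\lambda)=s(\lambda)$ and $d(\lambda)=(n,n)$ for some $n\ge1$. The infinite path $\lambda\lambda\lambda\cdots$ is periodic, so $\Lambda$ is not principal.

**Part 3.** By (F4), $\operatorname{dad}\mathcal G=0$ would make $A$ Morita equivalent to an AF algebra, which is impossible. Also by (F4), $\operatorname{dad}\mathcal G\le1$ forces $K_1(A)$ to be torsion-free. ∎

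## 7. Proof of Corollary C

Take the graph $\Sigma$ constructed in Section 6. If $A$ is stable, let $\mathcal G=\mathcal G_\Sigma$. If $A\cong p_vC^*(\Sigma)p_v$ is unital, let $\mathcal G=\mathcal G_\Sigma|_{Z(v)}$. In both cases $A\cong C_r^*(\mathcal G)$. The stated properties of $\mathcal G$ follow from (F1), Proposition 5.1 and Theorem B(3).

Now let $A$ be unital and put $X=Z(v)$. Every cylinder contains two disjoint nonempty cylinders, obtained by appending two different loops of degree $e_1$. So the compact, metrisable, totally disconnected space $X$ has no isolated points, and is a Cantor set. Since $\mathcal G$ is principal, $C(X)\subseteq A$ is a C\*-diagonal [Ku].

It remains to bound the diagonal dimension. By its definition [LLW], it suffices to approximate $\mathrm{id}_A$ pointwise by completely positive maps
$$A\xrightarrow{\psi}F_0\oplus\dots\oplus F_\kappa\xrightarrow{\phi}A$$
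with the following properties:

- each $F_j$ is finite-dimensional, with a specified diagonal;
- $\psi$ is contractive and sends $C(X)$ into the diagonal;
- each $\phi|_{F_j}$ is a \*-homomorphism sending matrix units to normalisers of $C(X)$.

We follow the nuclear dimension argument of [GWY]. Fix a finite set $\mathcal F\subseteq C_c(\mathcal G)$ and $\varepsilon>0$. Let $K$ be a symmetric compact open set containing $X$ and the supports of all elements of $\mathcal F$.

By [GWY, Proposition 7.1], there are open sets $U_0,\dots,U_\kappa\subseteq X$ and continuous functions $\eta_j:X\to[0,1]$, supported in $U_j$, such that each $K|_{U_j}$ generates a relatively compact subgroupoid $\mathcal H_j$ and
$$\sum_j\eta_j^2=1,\qquad|\eta_j(r(g))-\eta_j(s(g))|<\varepsilon\quad(g\in K).$$
Shrink each $U_j$ to a clopen set that still contains the support of $\eta_j$.

The groupoid $\mathcal H_j$ is covered by finitely many bisections, so its range fibres have uniformly bounded size. A shortest expression of an element as a word in $K|_{U_j}$ has distinct partial products, and so has uniformly bounded length. Hence $\mathcal H_j$ is compact and open.

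A compact principal ample groupoid is a finite disjoint union of products of a compact totally disconnected space with a finite full equivalence relation [GPS, Lemma 3.4]. Thus
$$C^*(\mathcal H_j)\cong\bigoplus_l C(Y_{j,l})\otimes M_{n_{j,l}}(\mathbb C),$$
with $C(U_j)$ as the standard diagonal.

Choose a finite clopen partition of each $Y_{j,l}$. Let $F_j\subseteq C^*(\mathcal H_j)$ consist of the matrix functions that are constant on each piece. Evaluation at one point of each piece defines a diagonal-preserving \*-homomorphism $\rho_j:C^*(\mathcal H_j)\to F_j$.

For $f\in\mathcal F$ we have $\eta_jf\eta_j\in C^*(\mathcal H_j)$. If the partitions are fine enough, then
$$\|\rho_j(\eta_jf\eta_j)-\eta_jf\eta_j\|<\varepsilon\qquad(f\in\mathcal F).$$
By Arveson's theorem, extend $\rho_j$ to a completely positive contraction $A\to F_j$. Define $\psi(a)=(\rho_j(\eta_ja\eta_j))_j$, and let $\phi$ be the sum of the inclusions $F_j\subseteq A$. These maps have the three required properties, since the standard matrix units of $F_j$ are indicator functions of compact open bisections.

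Finally, for $g\in K$,
$$\Big|1-\sum_j\eta_j(r(g))\eta_j(s(g))\Big|\le(\kappa+1)\varepsilon.$$
The C\*-norm is bounded by the $I$-norm, so
$$\|\phi\psi(f)-f\|\le(\kappa+1)\varepsilon\,(1+\|f\|_I)\qquad(f\in\mathcal F).$$
Since $\|\phi\psi\|\le\kappa+1$ and $C_c(\mathcal G)$ is dense in $A$, the diagonal dimension is at most $\kappa$. ∎
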